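\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\BO}{\mathbb{O}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\unif}{\mathrm{unif}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}

\title{Polynomial-Time Policy Learning for Observable POMDPs\\
with a Bounded Number of Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
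\maketitle

\begin{abstract}
Sequential decisions are often choices among a few actions, made from noisy
measurements of a hidden state. We study planning and learning in partially
observable Markov decision processes (POMDPs) whose measurements are
$\gamma$-observable and whose transitions are arbitrary. The best known
algorithms for this class take quasi-polynomial time, even with two actions. We
give algorithms that take polynomial time and use polynomially many episodes
whenever $\gamma$ and the number of actions $A$ are fixed. They need no
computational oracle, and the exponent does not depend on the number of states,
observations, or stages. The method runs backward induction over short blocks of
stages and represents each value function by multilevel Monte Carlo trees that all
histories share. For fixed $\gamma$ the exponent is $O(\log A)$, which is the
optimal order under the randomized Exponential Time Hypothesis.
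\end{abstract}

\section{Introduction}\label{sec:intro}

Many sequential decisions combine a small set of options with a large set of
possible measurements. A physician decides whether to continue a therapy after
reading a panel of tests. An engineer decides whether to service a machine after
reading its sensors. In both cases the state that matters is hidden, and a good
decision may depend on the whole record of earlier measurements. The standard model
for such problems is the partially observable Markov decision process (POMDP).

This paper concerns the computational cost of finding a near-optimal policy. The
problem is intractable in general (Papadimitriou and Tsitsiklis, 1987). We assume
$\gamma$-observability (Even-Dar et al., 2007): distributions of the hidden state
that are far apart produce distributions of the measurement that are far apart. The
transitions are left unrestricted. Under this assumption, Golowich, Moitra, and
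Rohatgi (2022a,b) obtain quasi-polynomial algorithms for planning, where the model
is known, and for learning, where it is not. They also show that quasi-polynomial
time is unavoidable under the Exponential Time Hypothesis (ETH) when all dimensions
of the model, including the number of actions, may grow. These results leave
undecided whether polynomial time is possible for a fixed set of actions, even a
binary one.

We show that it is possible, for both planning and learning. Consider $S$ hidden
states, $A$ actions, $N$ observations, and $T$ stages. Our learning algorithm finds
an $\varepsilon$-optimal policy with time and number of episodes at most
\[
(2ST/\varepsilon)^{O(\gamma^{-4}\log(2A/\gamma))}\,N^{O(1)} .
\]
The earlier exponent contains $\log(AN)$, whereas ours contains no $N$.
Observability forces $N\geq S$, so $N$ cannot be treated as a constant. We also show
that the factor $\log A$ cannot be removed.

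The method has three parts. First, we divide the horizon into blocks of logarithmic
length and perform backward induction over blocks. Within a block, a multilevel
estimator reduces the cost of each additional stage to a factor $\poly(A)$.
Likelihood ratios allow the same random trees to serve all preceding histories, so
costs add across blocks instead of multiplying. Second, we estimate the law of two
consecutive blocks by a recursive predictor whose error grows by a factor of only
$O(1/\gamma)$ per stage. Third, we discard all costs incurred after a likelihood
ratio becomes large. This device bounds the variance of the planner and also directs
exploration.

\subsection*{Related Literature}

The closest predecessors are the two papers of Golowich et al.\ (2022a,b). We use
their filter stability theorem, stated as Lemma~\ref{lem:stability}, and their idea
of restarting the filter from the state distribution of an exploration policy. Our
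lower bound adapts their reduction from satisfiability. Their algorithms tabulate
all recent histories of logarithmic length, and Section~\ref{sec:existing} explains
why avoiding this table requires a different method. Golowich et al.\ (2022b) ask
whether polynomially many episodes can be combined with quasi-polynomial time. For
fixed $A$ and $\gamma$, we make both polynomial.

Other work on POMDPs obtains efficiency in a different sense or under different
conditions. Jin et al.\ (2020) and Liu et al.\ (2022) use polynomially many episodes
but rely on intractable optimization oracles. Polynomial time is known for
deterministic transitions (Jin et al., 2020), and for planning with deterministic
observations that each leave boundedly many possible states (Burago et al., 1996).
Kara and Y\"uksel (2022) and Jordan and Kamgarpour (2026) study finite-window
policies, and Dobson et al.\ (2026) give a quasi-polynomial planner for decodable
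POMDPs.

Our planner belongs to the literature on randomized dynamic programming. Sparse
sampling (Kearns et al., 2002; McAllester and Singh, 1999; Lim et al., 2020) avoids
enumerating observations, at a cost exponential in the horizon. Reweighting one
sample to serve many states is the idea behind the methods of Rust (1997) and
Broadie and Glasserman (2004). Multilevel Monte Carlo is due to Heinrich (2001) and
Giles (2008). Recursive versions for Bellman equations and nested expectations appear
in Beck et al.\ (2023) and Syed and Wang (2023), and our within-block estimator is of
that type. Hoerger et al.\ (2019) apply multilevel sampling to POMDP simulators of
differing fidelity. Our contribution to this line is to share and store the
multilevel trees block by block, so that the exponential dependence falls on the
memory of the filter and not on the horizon.

Finally, our estimation step relates to the learning of hidden Markov models.
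Spectral methods (Hsu et al., 2012) need nondegenerate transitions. Kakade et al.\
(2023) and Liu and Moitra (2025) represent predictions through small spanning sets,
using conditional queries that are unavailable here. We build a spanning set from
ordinary episodes, by a test-and-enlarge loop in the spirit of multicalibration
(H\'ebert-Johnson et al., 2018). The exploration argument follows the
explore-or-exploit principle of Kearns and Singh (2002) and Brafman and Tennenholtz
(2002).

\subsection*{Structure of the Paper}

Section~\ref{sec:setup} defines the problem, and Section~\ref{sec:method} describes
the algorithm. Section~\ref{sec:properties} states its guarantees.
Section~\ref{sec:existing} compares it with the finite-window approach and gives the
lower bound. Section~\ref{sec:conclusion} concludes. Appendix~\ref{app:main} derives
the main theorem from four lemmas. The Supplementary Appendix proves these lemmas and
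the lower bound.

\section{Setup}\label{sec:setup}

Section~\ref{sec:framework} introduces the model, and Section~\ref{sec:problem}
states the planning and learning problems.

\subsection{Partially Observed Decision Framework}\label{sec:framework}

There are $T$ stages, $S$ hidden states, $A\geq2$ actions, and $N$ observations. The
initial state $X_0$ has distribution $\nu_0$. At stage $t$ the decision-maker chooses
an action $a_t$. The state then moves to $X_t$, according to a distribution that
depends only on $(t,X_{t-1},a_t)$. The decision-maker observes
$Y_t\sim\BO_t(\cdot\mid X_t)$ and receives the reward $r_t(Y_t)\in[0,1]$. We regard
$\BO_t$ as an $N\times S$ matrix whose columns are distributions.

\begin{assumption}[Observability]\label{asm:obs}
There is a known $\gamma\in(0,1]$ such that
$\|\BO_t\nu-\BO_t\nu'\|_1\geq\gamma\|\nu-\nu'\|_1$ for all $t$ and all state
distributions $\nu,\nu'$.
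\end{assumption}

\begin{example}[Unreliable Measurement]\label{ex:erasure}
Suppose that the measurement reports the state with probability $\gamma$ and is blank
otherwise. Then Assumption~\ref{asm:obs} holds. It also holds if the blank is
replaced by a uniformly random state, so that failed measurements cannot be
recognized.
\end{example}

We impose no mixing, rank, or reachability condition on the transitions.

\subsection{Planning and Learning Problems}\label{sec:problem}

A history is $h_t=(a_1,y_1,\ldots,a_t,y_t)$. A policy $\pi$ assigns a distribution of
the next action to each history, and $\BP^\pi$ denotes the resulting law of the
process. Welfare and regret are
\[
W(\pi)=\E_{\BP^\pi}\Big[\sum_{t=1}^T r_t(Y_t)\Big],\qquad
\Reg(\pi)=\max_{\pi'}W(\pi')-W(\pi),
\]
where the maximum is over all policies. We work with the costs $c_t=1-r_t$ and write
$C(\pi)=T-W(\pi)$.

In the \emph{planning} problem the model is given. In the \emph{learning} problem the
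algorithm knows only $S,A,N,T,\gamma$ and the reward functions.\footnote{If rewards
are observed but the functions $r_t$ are unknown, append the reward, rounded down to
a multiple of $\varepsilon/T$, to the observation. This preserves
Assumption~\ref{asm:obs}, multiplies $N$ by $O(T/\varepsilon)$, and changes each
welfare by at most $\varepsilon$.} It may run episodes, each started from $\nu_0$, in
which it chooses the actions and sees the observations. In both problems the output
is a randomized program that implements a policy. Every time bound below covers both
the construction of this program and its execution for one episode. Numerical inputs
are rational, polynomial factors in their bit length are suppressed, and drawing from
an explicitly listed distribution is an elementary operation.

\section{Learning the Optimal Policy}\label{sec:method}

Section~\ref{sec:block} replaces the POMDP by a model with short memory.
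Section~\ref{sec:backward} solves that model, and Section~\ref{sec:estimate}
estimates it and assembles the algorithm.

\subsection{Filter Stability and the Censored Block Model}\label{sec:block}

Fix an accuracy $\zeta\in(0,1/2]$ and set
\begin{equation}\label{eq:ell}
\ell=\lceil C_0\gamma^{-4}\log(S/\zeta)\rceil,
\end{equation}
where $C_0$ is the absolute constant in Lemma~\ref{lem:stability}. Let
$J=\lceil T/\ell\rceil$, $t_j=(j-1)\ell$ for $j\leq J$, and $t_{J+1}=T$. Block $j$
consists of stages $t_j+1,\ldots,t_{j+1}$.

A \emph{word} $u$ of block $j$ is a sequence of $|u|$ action--observation pairs that
starts at stage $t_j+1$. It is \emph{complete} if it ends at stage $t_{j+1}$.
Juxtaposition denotes concatenation. Suppose that $X_{t_j}\sim\nu$ and that the
actions in $u$ are imposed. Let $P_j(u\mid\nu)$ be the probability of the
observations in $u$, which is linear in $\nu$. Let $F_j(\nu,u)$ be the posterior
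distribution of the state at the end of $u$, chosen arbitrarily if
$P_j(u\mid\nu)=0$.

For a policy $\sigma$ on words, $\sigma(u)$ denotes the product of its action
probabilities along $u$. For a kernel $q(y\mid u,a)$, $q(u)$ denotes the product of
its observation probabilities along $u$. Thus $\sum_{|u|=L}\sigma(u)q(u)=1$ for each
length $L$. We write $\pi(u\mid h)$ for the action product of $\pi$ after the history
$h$.

\begin{lemma}[Golowich et al., 2022a, Theorem 4.1]\label{lem:stability}
There is an absolute constant $C_0$ such that, under Assumption~\ref{asm:obs} and
\eqref{eq:ell}, every $j<J$, state distribution $\nu$, and policy $\sigma$ satisfy
\[
\sum_{|w|=\ell}\sigma(w)P_j(w\mid\nu)\,\|F_j(\nu,w)-F_j(\unif,w)\|_1\leq\zeta,
\]
where $\unif$ is the uniform distribution on states.
\end{lemma}

See also Golowich et al.\ (2022b, Theorem 2.1, with $\phi=1/S$). Apart from textbook
facts, this is the only external result used in our upper bounds.

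The block model is built from \emph{reference distributions} $\mu_1,\ldots,\mu_J$ on
states, with $\mu_1=\nu_0$, and from kernels $q_1,\ldots,q_J$. The kernel $q_j$
covers blocks $j$ and $j+1$. We call the kernels \emph{$\zeta$-accurate} if
\begin{equation}\label{eq:accurate}
\sum_{|u|=L}|q_j(u)-P_j(u\mid\mu_j)|\leq\zeta
\qquad\text{for all $j$ and all }L\leq\min\{2\ell,T-t_j\},
\end{equation}
where the sum runs over both actions and observations. The algorithm needs the
kernels but not the $\mu_j$.

In the model, observations in block $j$ depend on earlier blocks only through the
complete word $w$ of block $j-1$. They follow the kernel
\[
p_j(y\mid u,a;w)=q_{j-1}(y\mid wu,a)\quad(j\geq2),
\]
and $p_1=q_1$ with $w=\emptyset$. Write $p_j(u\mid w)$ for the product along $u$, and
$\BM^\pi$ for the law of the history in this model under $\pi$.

\begin{definition}
Fix $\Lambda\geq1$. A word $u$ within block $j$ is \emph{admissible after $w$} if
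$p_j(v\mid w)\leq\Lambda q_j(v)$ for every prefix $v$ of $u$, including $u$. A
history is \emph{admissible} if each of its blocks, the last possibly incomplete, is
admissible after the preceding one. The \emph{censored cost} and its mean in the
model are
\[
c^\circ(h_T)=\sum_{t=1}^Tc_t(y_t)\I\{h_t\text{ is admissible}\},\qquad
\widehat C(\pi)=\E_{\BM^\pi}[c^\circ].
\]
\end{definition}

A history that becomes inadmissible stays so and incurs no further cost. Minimizing
$\widehat C$ therefore favors words that are rare under the reference distributions.

\subsection{Multilevel Backward Induction}\label{sec:backward}

Fix a block $j$. Let $g(w,u)=p_j(u\mid w)/q_j(u)$ if $u$ is admissible after $w$ and
$q_j(u)>0$, and let $g(w,u)=0$ otherwise. Then $0\leq g\leq\Lambda$ and
\begin{equation}\label{eq:weight}
q_j(u)\,g(w,u)=p_j(u\mid w)\I\{u\text{ is admissible after }w\}.
\end{equation}
Let $V$ be a continuation cost, that is, a function from complete words of block $j$
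to $[0,T-t_{j+1}]$. Write $c(v)$ for the cost of the last observation in a nonempty
word $v$. Define recursively
\begin{align*}
U(w,u)&=\begin{cases}g(w,u)V(u),&u\text{ complete},\\
\min_aQ(w,u,a),&\text{otherwise},\end{cases}\\
G(w,v)&=g(w,v)c(v)+U(w,v),\\
Q(w,u,a)&=\sum_yq_j(y\mid u,a)\,G(w,uay).
\end{align*}
By \eqref{eq:weight}, $(\MB_jV)(w)=U(w,\emptyset)$ is the Bellman operator of block
$j$ in the censored model.

We estimate $G$ and $Q$ at levels of increasing accuracy. Put $\widehat G_0=0$. For
$k\geq1$, put
\begin{align}
\widehat G_k(w,v)&=g(w,v)c(v)+\begin{cases}g(w,v)V(v),&v\text{ complete},\\
\min_a\widehat Q_k(w,v,a),&\text{otherwise},\end{cases}\nonumber\\
\widehat Q_k(w,u,a)&=\sum_{i=1}^k\frac1{8^{k-i}}\sum_{m=1}^{8^{k-i}}
\Big(\widehat G_i(w,uay_{im})-\widehat G_{i-1}(w,uay_{im})\Big).\label{eq:mlmc}
\end{align}
The $y_{im}$ are independent draws from $q_j(\cdot\mid u,a)$, and every recursive
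call uses fresh randomness. None of these draws depends on $w$. Once the recursion
tree has been drawn and the numbers $V(v)$ have been stored at its leaves, the
estimator can be evaluated at any $w$ without further calls to $V$.

Given an accuracy $\eta\in(0,1)$ and a failure probability $\delta$, set
\[
\eta_0=\frac{\eta}{8T},\qquad
k=\Big\lceil\log_2\frac{(5\sqrt A)^\ell\Lambda T}{\eta_0}\Big\rceil,
\]
and let $R$ be the least odd integer above $8\log(T(AN)^\ell/\delta)$. The
\emph{planner} starts from $\widehat V_{J+1}=0$. For $j=J,\ldots,1$, it draws and
stores $R$ independent trees for $\min_a\widehat Q_k(\cdot,\emptyset,a)$, with
$V=\widehat V_{j+1}$. It defines $\widehat V_j(w)$ as the median of their values at
$w$, clipped to $[0,T-t_j]$ and rounded down to a multiple of $\eta_0$.

The resulting policy $\hat\pi$ acts as follows. In block $j$, with preceding block
$w$ and current word $u$, it draws fresh estimates $\widehat Q_k(w,u,a)$ with
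$V=\widehat V_{j+1}$ and takes a minimizing action.

\subsection{Estimating the Block Model}\label{sec:estimate}

Let $\rho$ be a mixture of policies that we can run, and let $\mu_j$ be the law of
$X_{t_j}$ under $\rho$. For a sufficiently large absolute constant $C_1$, set
\[
\xi=\frac{\zeta(\gamma/17)^{2\ell}}{2\ell A^{2\ell}},\qquad
I=\lceil C_1N\log(2N/\xi)\rceil,\qquad \omega=\frac{\xi^2}{8N^3I}.
\]
We treat separately each block $j$ and each action sequence $(a_1,\ldots,a_L)$ with
$L\leq\min\{2\ell,T-t_j\}$. Running $\rho$ for $t_j$ stages and then imposing these
actions produces observations, which we relabel $Y_1,\ldots,Y_L$. We construct
predictors $\hat\theta_i=\hat\theta_i(Y_1,\ldots,Y_{i-1})$ of the conditional
distribution of $Y_i$. The first, $\hat\theta_1$, is an empirical distribution with
$\ell_1$ error at most $\xi$.

To pass from $\hat\theta_i$ to $\hat\theta_{i+1}$, we maintain a list of features
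$\phi_s(Y_1,\ldots,Y_{i-1})\in[-1,1]$, initially empty. Each feature comes with an
estimate $\widehat\Gamma_s$ of the table
\[
\Gamma_s(y,y')=\E[\phi_s\I\{Y_i=y,\,Y_{i+1}=y'\}].
\]
The estimate is a rounded sample mean over fresh episodes, with entrywise $\ell_1$
error at most $\omega$. Let $\hat v_s\in\mathbb R^N$ be its vector of row sums. For a
distribution $x$ on observations, consider the dual pair of linear programs
\begin{equation}\label{eq:lp}
\begin{split}
D(x)&=\min_\lambda\Big\{\Big\|x-\sum_s\lambda_s\hat v_s\Big\|_1
+\omega\|\lambda\|_1\Big\}\\
&=\max_f\big\{f^\top x:\ \|f\|_\infty\leq1,\ |f^\top\hat v_s|\leq\omega
\text{ for all }s\big\}.
\end{split}
\end{equation}
Let $\lambda(x)$ and $f(x)$ be the solutions returned by a fixed polynomial-time
solver.

In one \emph{pass}, we take the $N$ coordinates of $f(\hat\theta_i)$ as candidate
features and estimate their tables. Let $\widehat M$ be the $N\times N$ matrix whose
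$y$th column is the row-sum vector of the $y$th candidate. If
$\tr\widehat M\leq\xi/2$, we discard the candidates and stop. Otherwise we append
them to the list and make another pass. We make at most $I$ passes.

With the final list, we form the table
$\sum_s\lambda_s(\hat\theta_i)\widehat\Gamma_s$. We take the positive part of its row
$Y_i$ and normalize it to a distribution, using the uniform distribution if it is
zero. Rounding to a distribution on a fixed grid, with $\ell_1$ error at most $\xi$,
gives $\hat\theta_{i+1}$. Finally, $q_j(\cdot\mid u,a_L)$ is defined as
$\hat\theta_L$ for all words $u$ whose actions are $a_1,\ldots,a_{L-1}$.

Algorithm~\ref{alg:main} alternates estimation and planning. Its parameters are
\begin{equation}\label{eq:parameters}
K=ST+1,\quad \alpha=\frac{\varepsilon}{8ST^2},\quad
\Lambda=\frac{16KT^2}{\alpha\varepsilon},\quad
\zeta=\frac{\varepsilon}{48T^2\Lambda},\quad \eta=\frac\varepsilon8 .
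\end{equation}
Each of its $2K+1$ randomized steps is run with failure probability
$\delta/(2K+1)$.

\begin{algorithm}[h]
\caption{Learning by multilevel backward induction}\label{alg:main}
\begin{algorithmic}[1]
\State Let $\pi^0$ be the policy that always takes the first action
\For{$m=1$ \textbf{to} $K$}
\State Let $\rho$ be the uniform mixture of $\pi^0,\ldots,\pi^{m-1}$
\State Estimate $q_1,\ldots,q_J$ from episodes that begin with $\rho$
(Section~\ref{sec:estimate})
\State Let $\pi^m$ be the output of the planner on these kernels
(Section~\ref{sec:backward})
\EndFor
\State Estimate each of $W(\pi^1),\ldots,W(\pi^K)$ within $\varepsilon/4$ from fresh
episodes
\State \textbf{return} the policy with the largest estimate
\end{algorithmic}
\end{algorithm}

\section{Statistical and Computational Properties}\label{sec:properties}

The following theorem is our main result.

\begin{theorem}\label{thm:main}
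There is an absolute constant $C_2$ such that the following hold under
Assumption~\ref{asm:obs}, for all $\varepsilon,\delta\in(0,1)$.
\begin{itemize}
\item[(i)] \emph{Learning.} With probability at least $1-\delta$,
Algorithm~\ref{alg:main} returns a policy with regret at most $\varepsilon$. Its
running time and number of episodes are at most
\[
(2ST/\varepsilon)^{C_2\gamma^{-4}\log(2A/\gamma)}\,\big(N\log(2/\delta)\big)^{C_2}.
\]
\item[(ii)] \emph{Planning.} If the model is given, the same guarantee is attained in
time
\[
(2ST/\varepsilon)^{C_2\gamma^{-4}\log(2A)}\,\big(N\log(2/\delta)\big)^{C_2}.
\]
\end{itemize}
In particular, for fixed $A$ and $\gamma$, both problems are solvable in time
polynomial in $S$, $N$, $T$, $1/\varepsilon$, and $\log(1/\delta)$.
\end{theorem}

\begin{proof}
See Appendix~\ref{app:main}.
\end{proof}

The benchmark is the best of all history-dependent policies. The algorithm does not
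estimate the transition or observation matrices, which need not be identified. Its
only optimization subroutine is linear programming.

\begin{remark}[Size of near-optimal policies]
For fixed $A$ and $\gamma$, Theorem~\ref{thm:main} implies that every
$\gamma$-observable POMDP has an $\varepsilon$-optimal policy with a description of
polynomial size that can be executed in polynomial time. The finite-window approach
gives descriptions of quasi-polynomial size.
\end{remark}

\begin{remark}[Practical scope]
We have not optimized the constants, and the exponents are large when $\gamma$ is
small. The theorem classifies the complexity of the problem. We make no claim that
the algorithm is practical with the parameters in \eqref{eq:parameters}.
\end{remark}

\section{Existing Approach}\label{sec:existing}

The finite-window approach treats the last $\ell$ action--observation pairs as the
state of a fully observed process. It solves, and if necessary estimates, a model
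with $(AN)^\ell$ states. Golowich et al.\ (2022a) obtain in this way the planning
time $T(AN)^{O(\gamma^{-4}\log(ST/\varepsilon))}$, and Golowich et al.\ (2022b) obtain
the learning time
$(AN)^{O(\gamma^{-4}\log(SNT/(\varepsilon\gamma)))}\log(1/\delta)$.\footnote{Both
papers also give bounds in which $\gamma^{-4}\log$ is replaced by
$\gamma^{-2}\log^2$. These are larger for fixed $\gamma$.} Suppose that $A=2$,
$\gamma=1/2$, and $S=N=T=1/\varepsilon=n$. Both bounds are then $n^{O(\log n)}$,
while those of Theorem~\ref{thm:main} are $n^{O(1)}$.

\begin{remark}[Computational burden]
Any method that loses a factor polynomial in $n$ at each stage of a window of length
$\Theta(\log n)$ is quasi-polynomial. Ordinary sampling of observations has this
defect, because it needs polynomially many draws at each node. So does a predictor
whose error grows by a dimension-dependent factor at each stage. The estimator
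\eqref{eq:mlmc} and the programs \eqref{eq:lp} replace these two losses by
$\poly(A)$ and $O(1/\gamma)$. The estimator \eqref{eq:mlmc} would not suffice by
itself, since over the whole horizon its cost is exponential in $T$.
\end{remark}

The remaining dependence on the number of actions is necessary. The randomized ETH
states that, for some $c_0>0$, no bounded-error randomized algorithm decides 3-SAT on
$n$ variables in time $O(2^{c_0n})$. The next result is a version of the lower bound
of Golowich et al.\ (2022a, Theorem 6.4) that holds for each fixed $A$.

\begin{theorem}\label{thm:lower}
Under the randomized ETH, there is an absolute constant $c>0$ with the following
property. For every fixed $A\geq2$ and rational $\gamma\in(0,1/2]$, no algorithm
solves the planning problem for all $\gamma$-observable POMDPs with $A$ actions, with
regret at most $\varepsilon$ and success probability $2/3$, in time
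$O\big((SNT/\varepsilon)^{c\gamma^{-1}\log_2A}\big)$.
\end{theorem}

\begin{proof}
See Appendix~\ref{app:lower} in the supplement.
\end{proof}

Episodes of the hard instances are easy to simulate, so the bound applies to learning
as well. For fixed $\gamma\leq1/2$, the optimal exponent in both problems is
therefore $\Theta(\log A)$ under the randomized ETH.

\section{Conclusion}\label{sec:conclusion}

For a fixed number of actions and a fixed level of observability, near-optimal POMDP
policies can be computed and learned in polynomial time, whatever the transitions.
The quasi-polynomial hardness of observable POMDPs is thus due to large action sets,
and the number of observations contributes only a fixed polynomial factor. Our bounds
determine how the exponent grows with $A$. They do not determine how it grows as
$\gamma$ tends to zero.

\appendix
\part*{Appendix}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

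The proof rests on four lemmas, which are proved in Appendix~\ref{app:lemmas}.
Assumption~\ref{asm:obs} and \eqref{eq:ell} are in force throughout. The first two
lemmas concern the two subroutines.

\begin{lemma}\label{lem:planner}
Suppose that each distribution $q_j(\cdot\mid u,a)$ can be computed in time $\tau$.
With probability at least $1-\delta$, the planner returns $\hat\pi$ with
$\widehat C(\hat\pi)\leq\min_\pi\widehat C(\pi)+\eta$. Its running time is
$(2A)^{O(\ell)}\poly(\tau,N,T,\Lambda,1/\eta,\log(2/\delta))$.
\end{lemma}

\begin{lemma}\label{lem:estimation}
With probability at least $1-\delta$, the procedure of Section~\ref{sec:estimate}
returns $\zeta$-accurate kernels. The number of episodes, the computation outside the
execution of $\rho$, and the time to evaluate a kernel are all at most
$(2A/\gamma)^{O(\ell)}\poly(N,T,1/\zeta,\log(2/\delta))$. Evaluating a kernel does not
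require running $\rho$.
\end{lemma}

The third lemma compares the model with the true process. It needs no coverage
condition on the reference distributions, because censoring supplies the required
change of measure.

\begin{lemma}\label{lem:simulation}
If the kernels are $\zeta$-accurate, then every policy $\pi$ satisfies
\[
\big|\widehat C(\pi)-\E_{\BP^\pi}[c^\circ]\big|\leq3T^2\Lambda\zeta .
\]
\end{lemma}

The last lemma shows that a policy is rarely censored unless it reaches hidden states
that the reference distributions neglect.

\begin{lemma}\label{lem:censoring}
If the kernels are $\zeta$-accurate, then for every policy $\pi$ and every $\beta>0$,
\[
\BP^\pi(h_T\text{ is inadmissible})\leq\sum_{j=1}^J
\Big(\BP^\pi\big(\mu_j(X_{t_j})<\beta\big)+\frac{\Lambda^{-1}+\zeta}{\beta}\Big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) With probability at least $1-\delta$, all $2K+1$ randomized steps succeed. We
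work on this event.

Call a pair $(j,x)$ \emph{known after round $m$} if
$\BP^{\pi^i}(X_{t_j}=x)\geq\alpha$ for some $i\leq m$. There are at most $ST<K$
pairs, so some round $m\in\{1,\ldots,K\}$ makes no new pair known. Consider the
reference distributions and kernels of that round. A pair known after round $m-1$ has
$\mu_j(x)\geq\alpha/K$. Hence a pair with $\mu_j(x)<\alpha/K$ is still unknown after
round $m$, and $\BP^{\pi^m}(X_{t_j}=x)<\alpha$. Apply Lemma~\ref{lem:censoring} with
$\beta=\alpha/K$. Since $\zeta\leq1/\Lambda$, \eqref{eq:parameters} gives
\[
T\,\BP^{\pi^m}(h_T\text{ is inadmissible})
\leq T^2S\alpha+\frac{2KT^2}{\alpha\Lambda}=\frac\varepsilon4 .
\]

Let $\pi^\ast$ be an optimal policy. The total cost is at least $c^\circ$, equals
$c^\circ$ on admissible histories, and is at most $T$. Also
$3T^2\Lambda\zeta=\varepsilon/16$. Lemmas~\ref{lem:simulation}, \ref{lem:planner},
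and \ref{lem:simulation} again give
\begin{align*}
C(\pi^m)&\leq\E_{\BP^{\pi^m}}[c^\circ]+\frac{\varepsilon}{4}
\leq\widehat C(\pi^m)+\frac{5\varepsilon}{16}
\leq\widehat C(\pi^\ast)+\frac{7\varepsilon}{16}\\
&\leq\E_{\BP^{\pi^\ast}}[c^\circ]+\frac\varepsilon2
\leq C(\pi^\ast)+\frac\varepsilon2 .
\end{align*}
The final selection loses at most another $\varepsilon/2$. By Hoeffding's inequality
it needs $O(T^2\varepsilon^{-2}\log(K/\delta))$ episodes for each policy.

Each $\pi^m$ uses only the stored tables and trees of round $m$, so execution times
do not compound across rounds. The quantities $K$, $\Lambda$, and $1/\zeta$ are
polynomial in $ST/\varepsilon$, and hence
$\ell=O(\gamma^{-4}\log(2ST/\varepsilon))$. The stated bound now follows from
Lemmas~\ref{lem:planner} and \ref{lem:estimation}.

(ii) Take $\Lambda=S$, $\zeta=\varepsilon/(12ST^2)$, $\eta=\varepsilon/2$,
$\mu_1=\nu_0$, and $\mu_j=\unif$ for $j\geq2$. Let $q_j$ be the exact predictive
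kernel of the Bayes filter started from $\mu_j$. Restart this filter from $\unif$
whenever it meets an observation of probability zero. These kernels satisfy
\eqref{eq:accurate} with zero error and are computable in polynomial time.

For $j\geq2$ and each $w$, there is a state distribution $\nu$ with
$p_j(u\mid w)=P_j(u\mid\nu)$ for all $u$. Since $\nu\leq S\cdot\unif$, we have
$p_j(u\mid w)\leq Sq_j(u)$. Thus every history is admissible, and $c^\circ$ is the
total cost. By Lemmas~\ref{lem:planner} and \ref{lem:simulation}, one call to the
planner gives regret at most $\eta+6T^2S\zeta=\varepsilon$, within the stated time.
\end{proof}

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}\small
\item Beck, C., A. Jentzen, K. Kleinberg, and T. Kruse (2023): ``Nonlinear Monte
Carlo methods with polynomial runtime for Bellman equations of discrete time
high-dimensional stochastic optimal control problems,'' arXiv:2303.03390.
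\item Brafman, R. and M. Tennenholtz (2002): ``R-max: A general polynomial time
algorithm for near-optimal reinforcement learning,'' \emph{Journal of Machine
Learning Research}, 3.
\item Broadie, M. and P. Glasserman (2004): ``A stochastic mesh method for pricing
high-dimensional American options,'' \emph{Journal of Computational Finance}, 7.
\item Burago, D., M. de Rougemont, and A. Slissenko (1996): ``On the complexity of
partially observed Markov decision processes,'' \emph{Theoretical Computer Science},
157.
\item Dobson, O., V. Jog, and C. H. M. Shiu (2026): ``Quasipolynomial-time planning
for decodable POMDPs,'' arXiv:2611.09778.
\item Even-Dar, E., S. Kakade, and Y. Mansour (2007): ``The value of observation for
monitoring dynamic systems,'' \emph{IJCAI}.
\item Giles, M. (2008): ``Multilevel Monte Carlo path simulation,'' \emph{Operations
Research}, 56.
\item Golowich, N., A. Moitra, and D. Rohatgi (2022a): ``Planning in observable
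POMDPs in quasipolynomial time,'' arXiv:2201.04735.
\item Golowich, N., A. Moitra, and D. Rohatgi (2022b): ``Learning in observable
POMDPs, without computationally intractable oracles,'' \emph{NeurIPS};
arXiv:2206.03446.
\item H\'ebert-Johnson, \'U., M. Kim, O. Reingold, and G. Rothblum (2018):
``Multicalibration: Calibration for the (computationally-identifiable) masses,''
\emph{ICML}.
\item Heinrich, S. (2001): ``Multilevel Monte Carlo methods,'' in \emph{Large-Scale
Scientific Computing}, Springer.
\item Hoerger, M., H. Kurniawati, and A. Elfes (2019): ``Multilevel Monte-Carlo for
solving POMDPs online,'' arXiv:1907.09673.
\item Hsu, D., S. Kakade, and T. Zhang (2012): ``A spectral algorithm for learning
hidden Markov models,'' \emph{Journal of Computer and System Sciences}, 78.
\item Jin, C., S. Kakade, A. Krishnamurthy, and Q. Liu (2020): ``Sample-efficient
reinforcement learning of undercomplete POMDPs,'' \emph{NeurIPS}.
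\item Jordan, P. and M. Kamgarpour (2026): ``Model-based learning of near-optimal
finite-window policies in POMDPs,'' arXiv:2604.01024.
\item Kakade, S., A. Krishnamurthy, G. Mahajan, and C. Zhang (2023): ``Learning
hidden Markov models using conditional samples,'' arXiv:2302.14753.
\item Kara, A. D. and S. Y\"uksel (2022): ``Near optimality of finite memory feedback
policies in partially observed Markov decision processes,'' \emph{Journal of Machine
Learning Research}, 23.
\item Kearns, M., Y. Mansour, and A. Ng (2002): ``A sparse sampling algorithm for
near-optimal planning in large Markov decision processes,'' \emph{Machine Learning},
49.
\item Kearns, M. and S. Singh (2002): ``Near-optimal reinforcement learning in
polynomial time,'' \emph{Machine Learning}, 49.
\item Lim, M., C. Tomlin, and Z. Sunberg (2020): ``Sparse tree search optimality
guarantees in POMDPs with continuous observation spaces,'' \emph{IJCAI}.
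\item Liu, A. and A. Moitra (2025): ``Model stealing for any low-rank language
model,'' \emph{STOC}.
\item Liu, Q., A. Chung, C. Szepesv\'ari, and C. Jin (2022): ``When is partially
observable reinforcement learning not scary?'' \emph{COLT}.
\item McAllester, D. and S. Singh (1999): ``Approximate planning for factored POMDPs
using belief state simplification,'' \emph{UAI}.
\item Papadimitriou, C. and J. Tsitsiklis (1987): ``The complexity of Markov decision
processes,'' \emph{Mathematics of Operations Research}, 12.
\item Rust, J. (1997): ``Using randomization to break the curse of dimensionality,''
\emph{Econometrica}, 65.
\item Syed, Y. and G. Wang (2023): ``Optimal randomized multilevel Monte Carlo for
repeatedly nested expectations,'' arXiv:2301.04095.
\end{list}

\part*{Supplementary Appendix}

\section{Proofs of Lemmas~\ref{lem:planner}--\ref{lem:censoring}}\label{app:lemmas}

\subsection{Proof of Lemma~\ref{lem:planner}}

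Put $B=\Lambda T$ and $\kappa=5\sqrt A$. In Steps 1 and 2, the block $j$, the word
$w$, and the continuation cost $V$ are fixed.

\emph{Step 1: error of one tree.} We have
$\sum_yq_j(y\mid u,a)g(w,uay)\leq g(w,u)$. Indeed, if $g(w,u)=0$, then $g$ vanishes
on all extensions of $u$, and otherwise the inequality follows from
\eqref{eq:weight}. Backward induction gives $0\leq U(w,u)\leq g(w,u)(T-t_j-|u|)$.
Hence $0\leq G\leq B$.

Let $\|\cdot\|_{L^2}$ refer to the randomness of the tree. We claim that if $d$
stages of the block remain after $v$, then
\begin{equation}\label{eq:Gerror}
\|\widehat G_k(w,v)-G(w,v)\|_{L^2}\leq\kappa^dB2^{-k}\qquad\text{for all }k\geq0 .
\end{equation}
This is immediate if $k=0$ or $d=0$. Suppose that it holds for $d-1$. Let $d$ stages
remain after $u$, let $k\geq1$, and put $b=\kappa^{d-1}B$.

The expectation of \eqref{eq:mlmc} telescopes to
$\sum_yq_j(y\mid u,a)\E\widehat G_k(w,uay)$. The bias of $\widehat Q_k(w,u,a)$ is
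therefore at most $b2^{-k}$. The two terms of a level-$i$ difference estimate the
same number $G(w,uay_{im})$, so the difference has $L^2$ norm at most
$b2^{-i}+b2^{-(i-1)}=3b2^{-i}$. The differences are independent. The variance is thus
at most
\[
\sum_{i=1}^k\frac{9b^24^{-i}}{8^{k-i}}
=9b^24^{-k}\sum_{i=1}^k2^{-(k-i)}\leq18b^24^{-k}.
\]
The mean squared error is at most $19b^24^{-k}$. Bounding a maximum of squares by
their sum gives
\begin{equation}\label{eq:Qerror}
\Big\|\max_a|\widehat Q_k(w,u,a)-Q(w,u,a)|\Big\|_{L^2}
\leq\sqrt{19A}\,b2^{-k}\leq\kappa^dB2^{-k}.
\end{equation}
This proves \eqref{eq:Gerror} for $d$. For the planner's choice of $k$, the right
side of \eqref{eq:Qerror} is at most $\eta_0$.

\emph{Step 2: size of one tree.} Let $n_d(k)$ be the number of calls in a tree of
level $k$ with $d$ stages remaining. Then $n_0(k)=n_d(0)=1$. We claim that
$n_d(k)\leq(5A)^d16^k$. By induction on $d$,
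\[
n_d(k)\leq1+2A\sum_{i=1}^k8^{k-i}(5A)^{d-1}16^i
\leq1+4A(5A)^{d-1}16^k\leq(5A)^d16^k .
\]
Since $2^k\leq2\kappa^\ell B/\eta_0$, every tree used has size at most
\[
n=16\,(5^5A^3)^\ell(B/\eta_0)^4 .
\]

\emph{Step 3: uniform accuracy of the values.} Condition on the trees of the blocks
after $j$. Then $\widehat V_{j+1}$ is a fixed function with values in
$[0,T-t_{j+1}]$. By \eqref{eq:Qerror} and Markov's inequality, for each $w$, one tree
is within $2\eta_0$ of $(\MB_j\widehat V_{j+1})(w)$ with probability at least $3/4$.
By Hoeffding's inequality, the median fails to be so with probability at most
$e^{-R/8}$. Clipping cannot increase the error, and rounding adds at most $\eta_0$.
A union bound over at most $(AN)^\ell$ words and $T$ blocks shows that, with
probability at least $1-\delta$,
\begin{equation}\label{eq:residual}
\|\widehat V_j-\MB_j\widehat V_{j+1}\|_\infty\leq3\eta_0\qquad\text{for all }j .
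\end{equation}
Fix stored trees that satisfy \eqref{eq:residual}.

\emph{Step 4: performance of the policy.} For a policy $\sigma$ within block $j$,
which may depend on $w$, define
\[
(\MB_j^\sigma V)(w)=\sum_{v\neq\emptyset}\sigma(v)q_j(v)g(w,v)c(v)
+\sum_{u\text{ complete}}\sigma(u)q_j(u)g(w,u)V(u),
\]
where the words lie within block $j$. By \eqref{eq:weight}, the coefficients of $V$
are nonnegative and sum to at most one. The recursion for $U$ is the Bellman
recursion of this problem on the tree of words, so $\MB_jV=\min_\sigma\MB_j^\sigma V$.
Both operators are therefore monotone and nonexpansive in the supremum norm.

After an admissible history that ends with block $j-1$, the future of the censored
model depends only on the last block. Backward induction over blocks gives
$\min_\pi\widehat C(\pi)=(\MB_1\cdots\MB_J0)(\emptyset)$ and
$\widehat C(\hat\pi)=(\MB_1^{\hat\pi}\cdots\MB_J^{\hat\pi}0)(\emptyset)$. In
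particular, \eqref{eq:residual} implies
$\widehat V_1(\emptyset)\leq\min_\pi\widehat C(\pi)+3J\eta_0$.

Telescoping within block $j$ gives
\[
(\MB_j^\sigma V-\MB_jV)(w)=\sum_{|u|<t_{j+1}-t_j}\sigma(u)q_j(u)
\sum_a\sigma(a\mid u)\big(Q(w,u,a)-U(w,u)\big).
\]
Take $\sigma=\hat\pi$ and $V=\widehat V_{j+1}$. The chosen action minimizes a fresh
estimate of $Q$, so the inner sum is at most $2\eta_0$ by \eqref{eq:Qerror}. The
weights $\sigma(u)q_j(u)$ sum to one at each length. Hence
\[
\MB_j^{\hat\pi}\widehat V_{j+1}\leq\widehat V_j+3\eta_0+2(t_{j+1}-t_j)\eta_0 .
\]
Iterating over blocks yields
\[
\widehat C(\hat\pi)\leq\widehat V_1(\emptyset)+(3J+2T)\eta_0
\leq\min_\pi\widehat C(\pi)+8T\eta_0=\min_\pi\widehat C(\pi)+\eta .
\]

\emph{Step 5: running time.} An evaluation of $\widehat V_j$ visits at most $Rn$
nodes and computes $O(\ell)$ kernel values at each. It reads the stored leaf values
and does not call $\widehat V_{j+1}$. Building block $j$ takes at most $Rn$
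evaluations of $\widehat V_{j+1}$, and choosing an action takes at most $n$. The total
number of kernel evaluations and arithmetic operations is $O(T\ell R^2n^2)$. Because
stored values are rounded, bit lengths do not grow from block to block. \qed

\subsection{Proof of Lemma~\ref{lem:estimation}}

By Hoeffding's inequality, a table can be estimated to $\ell_1$ error $\omega$,
including rounding to a fixed grid, from $O(N^4\omega^{-2}\log(2N/\delta'))$ episodes,
with failure probability $\delta'$. The same number suffices for $\hat\theta_1$. This
holds conditionally on all earlier data, since the episodes are fresh. There are
$O(TA^{2\ell}\ell IN)$ estimates in total, so we can choose $\delta'$ such that all
of them succeed with probability at least $1-\delta$. We work on this event, and all
expectations below refer to a new episode.

Each linear program has at most $NI$ features. Its inputs lie on fixed grids, so their
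bit lengths do not grow over passes or stages. A kernel is evaluated by solving at
most $2\ell$ such programs on stored tables. This gives the resource bounds, and it
remains to prove accuracy.

\emph{Step 1: observability for signed vectors.} For every $z\in\mathbb R^S$ and
every stage $t$,
\begin{equation}\label{eq:signed}
\|z\|_1\leq(3/\gamma)\|\BO_tz\|_1 .
\end{equation}
To see this, let $s_0$ be the sum of the coordinates of $z$. Since $\BO_t$ preserves
sums, $|s_0|\leq\|\BO_tz\|_1$. The vector $z-s_0\unif$ has sum zero, so it is a
multiple of a difference of distributions. Assumption~\ref{asm:obs} gives
$\|z\|_1\leq|s_0|+\gamma^{-1}(\|\BO_tz\|_1+|s_0|)$, which implies \eqref{eq:signed}.

Now fix a block, an action sequence, and an index $i<L$. Let $Z$ be the conditional
distribution, given $Y_1,\ldots,Y_{i-1}$, of the hidden state that emits $Y_i$. Let
$\BO$ be the observation matrix at that stage. The true prediction is
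$\theta_i=\BO Z$. Put $e_i=\E\|\hat\theta_i-\theta_i\|_1$.

Let $\Gamma$ be the linear map that sends a distribution of this hidden state to the
joint distribution of $(Y_i,Y_{i+1})$. It is a stochastic matrix, so it does not
increase $\ell_1$ norms. With $z_s=\E[\phi_sZ]$, iterated expectations give
$\Gamma_s=\Gamma z_s$. The row sums of $\Gamma_s$ are
$v_s=\BO z_s=\E[\phi_s\theta_i]$. Moreover, $\|\hat v_s-v_s\|_1\leq\omega$ and
$\|\hat v_s\|_2\leq2$.

\emph{Step 2: the stopping test is met within $I$ passes.} At the start of a pass,
let
\[
\Sigma=\omega^2\mathrm{Id}_N+\sum_s\hat v_s\hat v_s^\top .
\]
The list has at most $N(I-1)$ features. Every $f$ that is feasible in \eqref{eq:lp}
therefore satisfies $f^\top\Sigma f\leq\omega^2NI$. The matrix $\widehat M$ estimates
$M=\E[\theta_if(\hat\theta_i)^\top]$ with $\ell_1$ error at most $\omega$ in each
column. Hence $\|\widehat M-M\|_{\mathrm{op}}\leq\sqrt N\omega\leq\xi/(4N)$.

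Suppose that $\tr\widehat M>\xi/2$. Computing the trace in an orthonormal eigenbasis
of $\Sigma$, we find a unit eigenvector $x$ with $x^\top\widehat Mx>\xi/(2N)$. Let
$\varsigma^2$ be its eigenvalue. Every feasible $f$ has
$|x^\top f|\leq\omega\sqrt{NI}/\varsigma$, and $|x^\top\theta_i|\leq1$. Thus
\[
\frac{\xi}{4N}<x^\top Mx\leq\frac{\omega\sqrt{NI}}{\varsigma},
\qquad\text{so that}\qquad
\varsigma<\frac{4N^2I\omega}{\xi}=\frac{\xi}{2N}<\|\widehat M^\top x\|_2 .
\]
The positive semidefinite matrix $\Sigma^{-1/2}\widehat M\widehat M^\top\Sigma^{-1/2}$
consequently has an eigenvalue above one. Appending the candidates replaces $\Sigma$
by $\Sigma+\widehat M\widehat M^\top$, and so at least doubles its determinant.

The determinant starts at $\omega^{2N}$ and never exceeds $(5NI)^N$. If all $I$ tests
failed, we would have
\[
2^I\leq(5NI/\omega^2)^N=(320N^7I^3/\xi^4)^N .
\]
This is false for $I=\lceil C_1N\log(2N/\xi)\rceil$ with $C_1$ sufficiently large.

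\emph{Step 3: growth of the prediction error.} In the pass at which the test is met,
$\tr M\leq\xi/2+N\omega\leq\xi$. The list used in that pass is the final list. By
\eqref{eq:lp} and $\|f\|_\infty\leq1$,
\begin{equation}\label{eq:ED}
\E D(\hat\theta_i)=\E[f(\hat\theta_i)^\top\hat\theta_i]\leq\tr M+e_i\leq\xi+e_i .
\end{equation}
Write $\lambda=\lambda(\hat\theta_i)$. By \eqref{eq:signed},
\begin{align}
\Big\|\sum_s\lambda_s\widehat\Gamma_s-\Gamma Z\Big\|_1
&\leq\omega\|\lambda\|_1+\Big\|\sum_s\lambda_sz_s-Z\Big\|_1
\leq\omega\|\lambda\|_1+\frac3\gamma\Big\|\sum_s\lambda_sv_s-\theta_i\Big\|_1
\nonumber\\
&\leq\frac4\gamma\big(D(\hat\theta_i)+\|\hat\theta_i-\theta_i\|_1\big).
\label{eq:table}
\end{align}
The last step uses $\omega\|\lambda\|_1\leq D(\hat\theta_i)$ and
$\|\sum_s\lambda_sv_s-\hat\theta_i\|_1\leq D(\hat\theta_i)$.

Row $y$ of $\Gamma Z$ has total mass $\theta_i(y)$, and its normalization is the true
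prediction $\theta_{i+1}$ when $Y_i=y$. Taking positive parts cannot increase the
distance to this nonnegative row. For nonnegative vectors $b,b'$ with normalizations
$\bar b,\bar b'$, including the case $b'=0$, the triangle inequality gives
\[
\|b\|_1\|\bar b'-\bar b\|_1
\leq\big|\|b\|_1-\|b'\|_1\big|+\|b'-b\|_1\leq2\|b'-b\|_1 .
\]
Sum this over rows, take expectations, and add the rounding error. By \eqref{eq:ED}
and \eqref{eq:table},
\[
e_{i+1}\leq\frac8\gamma(2e_i+\xi)+\xi\leq\frac{16}\gamma(e_i+\xi).
\]
Hence $e_{i+1}+\xi\leq(17/\gamma)(e_i+\xi)$. Since $e_1\leq\xi$, we obtain
$e_L\leq(17/\gamma)^{2\ell}\xi=\zeta/(2\ell A^{2\ell})$.

\emph{Step 4: accuracy of the kernels.} Fix an action sequence of length
$L\leq2\ell$. Replace the true one-step kernels by the estimated ones, one stage at a
time, starting from the last stage. Each replacement changes the joint distribution
in $\ell_1$ by the mean prediction error under the true law of the preceding
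observations. By Step 3, applied to the corresponding prefix of the action sequence,
this is at most $\zeta/(2\ell A^{2\ell})$. Summing over the $L$ stages and the $A^L$
action sequences proves \eqref{eq:accurate}. \qed

\subsection{Proof of Lemma~\ref{lem:simulation}}

Couple histories with laws $\BP^\pi$ and $\BM^\pi$ block by block, using a maximal
coupling of the next block as long as they agree. Let $E_j$ be the event that they
agree up to stage $t_j$, that this common history is admissible, and that they differ
in block $j$. Outside $\bigcup_jE_j$, the histories either agree throughout or share
an inadmissible prefix. In both cases their censored costs are equal. Since
$0\leq c^\circ\leq T$ and $J\leq T$, it suffices to prove
$\Pr(E_j)\leq3\Lambda\zeta$.

For $j=1$, \eqref{eq:accurate} and $\mu_1=\nu_0$ give $\Pr(E_1)\leq\zeta/2$.

Let $j\geq2$. Write a history of length $t_j$ as $h=h'w$, where $w$ is block $j-1$.
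Let $b(h)$ be the true posterior of $X_{t_j}$, and put $\bar b(w)=F_{j-1}(\unif,w)$.
With $u$ ranging over complete words of block $j$, define
\[
\Delta(w)=\max_\sigma\frac12\sum_u\sigma(u)
\big|P_j(u\mid\bar b(w))-p_j(u\mid w)\big|\in[0,1].
\]
By linearity, all $\sigma,\nu,\nu'$ satisfy
\begin{equation}\label{eq:linear}
\sum_u\sigma(u)|P_j(u\mid\nu)-P_j(u\mid\nu')|\leq\|\nu-\nu'\|_1 .
\end{equation}
Given the common history $h$, the next blocks therefore differ with probability at
most $\frac12\|b(h)-\bar b(w)\|_1+\Delta(w)$. The probability that both histories
equal $h$ is at most $\min\{\BP^\pi(h),\BM^\pi(h)\}$. Thus
\begin{equation}\label{eq:split}
\Pr(E_j)\leq\frac12\sum_h\BP^\pi(h)\|b(h)-\bar b(w)\|_1
+\sum_{h\text{ admissible}}\BM^\pi(h)\Delta(w).
\end{equation}
The first term is at most $\zeta/2$, by Lemma~\ref{lem:stability} applied
conditionally on $h'$ with $\nu=b(h')$.

For admissible $h$, we have
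$\BM^\pi(h)\leq\Lambda\,\BM^\pi(h')\,\pi(w\mid h')\,q_{j-1}(w)$. Abbreviate
$P(\cdot)=P_{j-1}(\cdot\mid\mu_{j-1})$ and $q=q_{j-1}$. By \eqref{eq:accurate}, the
second term of \eqref{eq:split} is at most
\begin{equation}\label{eq:second}
\Lambda\Big(\zeta+\max_{\sigma'}\sum_w\sigma'(w)P(w)\Delta(w)\Big).
\end{equation}

Let $\tilde b(w)=F_{j-1}(\mu_{j-1},w)$, and let $\sigma_w$ attain the maximum in
$\Delta(w)$. We have $P(w)P_j(u\mid\tilde b(w))=P(wu)$ and
$q(w)p_j(u\mid w)=q(wu)$. Together with \eqref{eq:linear}, these identities give
\begin{align*}
2P(w)\Delta(w)\leq{}&P(w)\|\bar b(w)-\tilde b(w)\|_1+\sum_u|P(wu)-q(wu)|\\
&+|q(w)-P(w)|\sum_u\sigma_w(u)p_j(u\mid w).
\end{align*}
The last sum equals one. Multiply by $\sigma'(w)\leq1$ and sum over $w$. The first
term contributes at most $\zeta$ by Lemma~\ref{lem:stability}, and each of the other
two contributes at most $\zeta$ by \eqref{eq:accurate}. Hence \eqref{eq:second} is at
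most $5\Lambda\zeta/2$, and $\Pr(E_j)\leq3\Lambda\zeta$. \qed

\subsection{Proof of Lemma~\ref{lem:censoring}}

Fix $j$ and a history $h$ of length $t_j$ with last block $w$. Let $\mathcal E$ be
the set of complete words of block $j$ that are inadmissible after $w$. Each has a
unique shortest prefix $v$ with $p_j(v\mid w)>\Lambda q_j(v)$. Let $\mathcal V$ be
the set of these prefixes. No member of $\mathcal V$ extends another, and
$\mathcal E$ consists of all their completions. Therefore
\[
\sum_{u\in\mathcal E}\pi(u\mid h)q_j(u)=\sum_{v\in\mathcal V}\pi(v\mid h)q_j(v)
\leq\frac1\Lambda\sum_{v\in\mathcal V}\pi(v\mid h)p_j(v\mid w)\leq\frac1\Lambda .
\]
By \eqref{eq:accurate},
$\sum_{u\in\mathcal E}\pi(u\mid h)P_j(u\mid\mu_j)\leq\Lambda^{-1}+\zeta$.

Given $h$ and $X_{t_j}=x$, block $j$ equals $u$ with probability
$\pi(u\mid h)P_j(u\mid x)$, where $x$ also denotes the point mass at $x$. If
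$\mu_j(x)\geq\beta$, linearity gives $P_j(u\mid x)\leq P_j(u\mid\mu_j)/\beta$. The
conditional probability of $\mathcal E$ is then at most $(\Lambda^{-1}+\zeta)/\beta$.
Averaging over $(h,x)$ and summing over $j$ proves the lemma. \qed

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Fix $A$ and $\gamma$, and take a 3-SAT formula with $n$ variables and $m=O(n^3)$
distinct clauses. Put $b=\lfloor\log_2A\rfloor$, so that $\log_2A\leq2b$. Divide the
variables into $T=\lceil n/b\rceil$ groups of size at most $b$. Map the actions at
stage $t$ onto the assignments of group $t$.

The hidden state is a clause together with a binary flag. Initially the clause is
uniform and the flag is zero. The clause never changes. The flag becomes one, and
stays one, when an action satisfies the clause. Each observation reports the state
with probability $\gamma$ and is blank otherwise, so Assumption~\ref{asm:obs} holds
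by Example~\ref{ex:erasure}. The cost is one if the observation at stage $T$ reports
a zero flag, and all other costs are zero. Here $S=2m$ and $N=2m+1$. Set
\[
\varepsilon=\frac{\gamma(1-\gamma)^{T-1}}{2m}.
\]

Suppose that the formula is satisfiable, so that the optimal cost is zero. Feeding
$T-1$ blanks to a policy $\pi$ produces a random assignment. Let $p$ be the
probability that this assignment violates the formula. The occurrence of blanks is
independent of the clause and of the randomness of the policy. Hence
\[
\Reg(\pi)=C(\pi)\geq(1-\gamma)^{T-1}\cdot\frac pm\cdot\gamma=2p\varepsilon .
\]
A policy with regret at most $\varepsilon$ thus yields a satisfying assignment with
probability at least $1/2$. Assignments can be checked, so a constant number of runs
of the supposed algorithm decides 3-SAT with bounded error.

For $\gamma\leq1/2$ we have $1-\gamma\geq4^{-\gamma}$. Since $T-1\leq n/b$, it follows
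that $SNT/\varepsilon\leq\poly(n)\,4^{\gamma n/b}$. As $A$ and $\gamma$ are fixed, the
total running time is at most
\[
\poly(n)\,4^{cn(\log_2A)/b}\leq\poly(n)\,2^{4cn}.
\]
For $c<c_0/4$, this contradicts the randomized ETH. \qed

\end{document}
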